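\documentclass[11pt]{amsart}
\usepackage{a4wide,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{remark}[prop]{Remark}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\Fluct}{\mathrm{Fluct}_N}
\newcommand{\fluct}{\mathrm{fluct}_N}
\newcommand{\Per}{\mathrm{Per}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Fock}{\mathfrak{F}}

\begin{document}
\title{An Area Law and a Topological Entropy Bound for Laughlin States}
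\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the real-space entanglement of the Laughlin wave function at filling $1/m$, for every integer $m\geq1$. Using local laws for the associated Coulomb gas on all dyadic scales down to the microscale, we prove the area law: the von Neumann entropy and all R\'enyi entropies of a large Lipschitz region in the droplet are bounded above and below by constant multiples of its perimeter, uniformly in the number of particles. As far as we know, this had been proved only for free fermions, $m=1$. We then turn the transport method for fluctuations into a family of unitary operators, and deduce that the Levin--Wen topological entanglement entropy is at least the predicted value $\log\sqrt m$ on arbitrary mesoscales. No spectral gap or decay of correlations is assumed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
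\subsection{General Set-Up}
Fix an integer $m\geq 1$. The \textit{Laughlin state} \cite{La83} is the unit vector of $L^2(\C^N)$ given by
\begin{equation}\label{Laughlin}
\Psi(z_1,\dots,z_N):=c_N\prod_{i<j}(z_i-z_j)^m\prod_{i=1}^Ne^{-m|z_i|^2/2}.
\end{equation}
It describes fermions for odd $m$ and bosons for even $m$, and is the basic model of the fractional quantum Hall effect. Our subject is the entanglement in this state between a measurable set $\Omega\subset\C$ and its complement. Sorting the particles according to the side on which they fall turns $\Psi$ into the kernel
\begin{equation}\label{kernel}
\Psi_\Omega(X,Y):=\binom Nn^{1/2}\Psi(X,Y),\qquad X\in\Omega^n,\quad Y\in(\Omega^c)^{N-n},\quad 0\leq n\leq N,
\end{equation}
which we set to zero when the two particle numbers do not add up to $N$. This kernel has Hilbert--Schmidt norm one. The \textit{reduced density matrix} is $\varrho_\Omega:=\Psi_\Omega\Psi_\Omega^*$, and the \textit{R\'enyi entropies} are
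\begin{equation}
S_\alpha(\Omega):=\frac{1}{1-\alpha}\log\Tr\varrho_\Omega^\alpha,\qquad \alpha>0.
\end{equation}
They are nonincreasing in $\alpha$. The limiting cases are the \textit{von Neumann entropy} $S(\Omega)=S_1(\Omega)=-\Tr\varrho_\Omega\log\varrho_\Omega$ and $S_\infty(\Omega)=-2\log\|\Psi_\Omega\|_\op$.

\subsection{The Associated Coulomb Gas}
The probability measure $\P$ with density $|\Psi|^2$ is the two-dimensional Coulomb gas at inverse temperature $\beta=2m$, in blown-up coordinates. Its equilibrium measure $\mu$ has density $1/\pi$ on the \textit{droplet} $\Sigma:=\{|z|\leq\sqrt N\}$. We write
\begin{equation}
\fluct:=\sum_{i=1}^N\delta_{z_i}-\mu,\qquad \Fluct(f):=\int f\,d\fluct,\qquad \mu(f):=\int f\,d\mu.
\end{equation}
The entropies are not averages of observables under $\P$. They depend on the phase of $\Psi$, and on the factor $\prod(x_i-y_j)^m$ which couples every particle in $\Omega$ to every particle outside.

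\subsection{Expected Asymptotics}
Despite this long-range coupling, the entropy of a large smooth region in the droplet is predicted \cite{KP06,LW06} to behave as
\begin{equation}\label{prediction}
S(\Omega)=\sigma|\partial\Omega|-\gamma\, b(\Omega)+o(1),\qquad \gamma=\log\sqrt m,
\end{equation}
where $\sigma>0$ and $b(\Omega)$ is the number of components of $\partial\Omega$. That the entropy has the order of the perimeter is the \textit{area law}. The constant $\gamma$ is the \textit{topological entanglement entropy}. Levin and Wen \cite{LW06} isolate it by cutting an annulus into four consecutive pieces, calling two opposite pieces $\sA$ and $\sC$ and the union of the other two $\sB$, and forming
\begin{equation}\label{CMI}
I(\sA:\sC\,|\,\sB):=S(\sA\sB)+S(\sB\sC)-S(\sB)-S(\sA\sB\sC).
\end{equation}
Here juxtaposition denotes union. Boundary and corner terms cancel in (\ref{CMI}), and the prediction becomes $I(\sA:\sC\,|\,\sB)\to2\gamma=\log m$.

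\subsection{Statement of Results}
Our upper bound needs no regularity, once the boundary is measured on every dyadic scale.
\begin{defi}
Let $\mathcal D_j$ be the grid of half-open dyadic squares of side $2^j$. For a nonempty bounded set $\Omega$, let $N_j$ be the number of squares of $\mathcal D_j$ that meet $\partial\Omega$, and let $J$ be the largest integer with $2^J\leq1+\mathrm{diam}\,\Omega$. We set
\begin{equation}
\Per(\Omega):=\sum_{j=0}^J(1+j)^3N_j.
\end{equation}
\end{defi}
If $\partial\Omega$ is a curve of length $L\geq1$, or if $\Omega$ is a translate of $L\Omega_0$ for a fixed bounded Lipschitz domain $\Omega_0$, then $N_j\lesssim1+2^{-j}L$ and hence $\Per(\Omega)\lesssim L$.

\begin{theo}[Upper Bound]\label{upper}
For every $\alpha\in(0,\infty]$ there is a constant $C$, depending only on $m$ and $\alpha$, such that for all $N$ and all nonempty bounded measurable $\Omega\subset\C$,
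\begin{equation}
S_\alpha(\Omega)\leq C\,\Per(\Omega).
\end{equation}
\end{theo}

Inside the droplet this is the right order.

\begin{theo}[Area Law]\label{area}
Let $\Omega_0$ be a bounded Lipschitz domain. There are $c,L_0>0$, depending only on $m$ and $\Omega_0$, such that the following holds. If $L\geq L_0$ and $\Omega=z_0+L\Omega_0$ is at distance at least $L_0$ from $\Sigma^c$, then for every $\alpha\in(0,\infty]$
\begin{equation}
cL\leq S_\alpha(\Omega)\leq CL,
\end{equation}
with $C$ depending only on $m$, $\Omega_0$ and $\alpha$.
\end{theo}

No relation between $L$ and $N$ is required beyond the inclusion of $\Omega$ in the droplet. Theorem \ref{upper} also shows that $\Psi$ is well approximated by states of Schmidt rank $e^{O(L)}$; see Corollary \ref{consequences}.

For the last result, write $\|(s,t)\|:=\max(|s|,|t|)$ and cut the annulus $\{1<\|(s,t)\|<4\}$ into its parts $\sA_0$, $\sB_0$ and $\sC_0$ where $t>1$, $|t|\leq1$ and $t<-1$ respectively. Fix a smooth diffeomorphism $\Theta$ of the plane and a square $Q_0$ containing $\Theta([-5,5]^2)$. We consider sequences $L=L(N)$ and $z_0=z_0(N)$ such that, for some fixed $\epsilon>0$,
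\begin{equation}\label{bulk}
L\to\infty\qquad\text{and}\qquad z_0+LQ_0\subset\{|z|\leq(1-\epsilon)\sqrt N\}.
\end{equation}

\begin{theo}[Topological Entropy]\label{topological}
Assume (\ref{bulk}). Let $\sA=z_0+L\Theta(\sA_0)$, and define $\sB$ and $\sC$ in the same way. Then
\begin{equation}
\liminf_{N\to\infty}I(\sA:\sC\,|\,\sB)\geq\log m.
\end{equation}
\end{theo}

The scale $L$ may be macroscopic, or may diverge arbitrarily slowly. Two parts of (\ref{prediction}) are not proved here: the convergence of $S(\Omega)/L$, and the upper bound matching Theorem \ref{topological}. Our arguments treat all $m$ alike, including the large values for which the gas is believed to freeze, and we expect those two statements to need information about its phase.

\subsection{Relation to Other Work}
For $m=1$ the state is a Slater determinant and the entropies are traces of functions of a Toeplitz operator. The area law was computed in that case in \cite{RS09}, and proved with the exact coefficient in \cite{CE20} and \cite{LSS21}. These are the closest rigorous results that we know of, and their reduction to a one-particle problem is unavailable for $m\geq2$. For such $m$, (\ref{prediction}) has been tested numerically, see for instance \cite{HZS07,ZM12} and the recent \cite{SB26}, and was derived in \cite{DRR12} from a generalized screening hypothesis. General area laws such as \cite{H07,AAG22} concern lattice systems with finite-dimensional sites and assume a spectral gap.

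The inequality between the topological entanglement entropy and its predicted value was discovered in \cite{KLLRS23}. Levin \cite{Le24} derived it from a short list of assumptions on states carrying anyons, and \S\ref{SSA section} is an approximate version of his argument. Our contribution to Theorem \ref{topological} is to construct such states from $\Psi$. For gapped lattice systems, loop operators that insert a unit of flux were built in \cite{BBDF20,KS20}. The link between perfect screening and the smallness of density fluctuations projected to the lowest Landau level goes back to \cite{GMP86}.

Our approach has two ideas in common with Peilen's treatment of $\beta$-ensembles \cite{P24}, which builds on the local laws of \cite{AS21} and on the transport method of \cite{J98,BLS18,LS18}. The first is to write the nonlocal part of the interaction in terms of smooth linear statistics, and to sum local laws over dyadic scales down to a minimal scale of order one, so that no logarithm is lost. The second, which we take from it for Theorem \ref{topological}, is that a well-chosen transport costs only an anisotropy term, which vanishes on every mesoscale. For the planar gas, the resulting central limit theorem is due to \cite{LS18,BBNY19,S23}, and we quote it. The local laws that we need must hold jointly along a curve. We prove them using the isotropic averaging of Thoma \cite{T24,T25} and the random Lagrange polynomials of Ameur \cite{A18}. The grouping of pairs of particles in \S\ref{Section Upper} is that of the fast multipole method \cite{GR87}.

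\subsection{Outline of the Proof}
In \S\ref{Section Basic} we collect some facts on kernels and state the local laws, whose proofs are in Appendix \ref{Appendix}.

\S\ref{Section Upper} proves Theorem \ref{upper}. Pairs of particles that face each other across $\partial\Omega$ at distance $O(1)$ contribute a factor of finite rank. Pairs at distance about $2^j$ interact through polynomial linear statistics of squares of side $2^j$. Once these statistics are specified to a suitable precision, at an entropy cost $O((1+j)^3)$ per square, the two sides are almost decoupled. Only $O(2^{-j}L)$ squares are involved, so the total cost is $O(L)$.

\S\ref{Section Lower} proves the lower bound. We place about $L$ well-separated sites on the boundary and freeze the particles away from them. What remains is close to a tensor product over the sites, most of whose factors are entangled by a definite amount.

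\S\ref{Section Topological} proves Theorem \ref{topological}. The transport used to study $\Fluct(f)$ is along $\nabla f$. We rotate it by a right angle and lift its flow to a unitary operator $e^{iK_f}$. The generator satisfies
\begin{equation}\label{anisotropy}
\sum_{i=1}^NK_f^{(i)}\Psi=\left(\mu(f)+\frac12\iint_{x\neq y}\frac{\dbar f(x)-\dbar f(y)}{x-y}\,d\fluct(x)\,d\fluct(y)\right)\Psi,
\end{equation}
and the double integral is the anisotropy term. Its smallness makes $\Psi$ an approximate eigenvector. When $f$ goes from $0$ to $2\pi$ across a thick loop, $e^{iK_f}$ acts only on that loop, and a crossing of two such loops produces the phase $e^{\pm2\pi i/m}$. This yields $m$ states which can be told apart on the whole annulus but not on its two halves.

\section{Basic Results}\label{Section Basic}
We write $D(x,r)$ for a disc and $\#E$ for the number of particles in a set $E$. Constants may depend on $m$ but never on $N$.

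\subsection{Kernels and Entropies}
Let $\|\cdot\|_p$ be the Schatten quasi-norm, so that $\|K\|_2$ is the $L^2$ norm of the kernel $K$ and $\Tr\varrho_\Omega^\alpha=\|\Psi_\Omega\|_{2\alpha}^{2\alpha}$. For $0<p\leq1$ we have the standard inequalities
\begin{equation}\label{Schatten}
\Big\|\sum_iK_i\Big\|_p^p\leq\sum_i\|K_i\|_p^p,\qquad \|K\|_p^p\leq\mathrm{rank}(K)\,\|K\|_2^p.
\end{equation}
Multiplying $K(X,Y)$ by $u(X)v(Y)$ with $|u|,|v|\leq1$ does not increase $\|K\|_p$.

A \textit{rectangle} is the product of a set of $X$'s and a set of $Y$'s. Suppose that the domain of $K$ is partitioned into countably many rectangles $R$, or that $K_\omega$ is obtained by freezing some coordinates of $X$ and some of $Y$ at the value $\omega$. Testing against $u(X)v(Y)$ and applying Cauchy--Schwarz gives
\begin{equation}\label{freezing}
\|K\|_\op^2\leq\sum_R\|K\indic_R\|_\op^2,\qquad \|K\|_\op^2\leq\int\|K_\omega\|_\op^2\,d\omega.
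\end{equation}
Both are equalities for $\|\cdot\|_2$. We also use that $|K|\leq K'$ implies $\|K\|_\op\leq\|K'\|_\op$.

Let $\Fock(E)$ be the Fock space over $L^2(E)$, symmetric or antisymmetric according to the parity of $m$. An ordered partition $E_1,\dots,E_q$ of $\C$ identifies $\Fock(\C)$ with $\Fock(E_1)\otimes\dots\otimes\Fock(E_q)$, as in (\ref{kernel}). Let $E$ be a union of \textit{consecutive} sets of the partition. For an $N$-particle vector, the partial trace onto the corresponding factors is $\varrho_E$, because reordering the variables produces the same sign in the vector and in its conjugate. If a unitary $U$ on $L^2(\C)$ is the identity on $L^2(E^c)$, then $U^{\otimes N}$ acts on these factors only. We will apply entropy inequalities only to consecutive unions, so fermions need no separate treatment.

\subsection{Local Laws}
The first estimate bounds the number of points from above, on sets of any shape.
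\begin{lem}[Overcrowding]\label{crowding}
For every measurable $\tau:\C\to[0,\infty)$,
\begin{equation*}
\E\exp\Big(\sum_{i=1}^N\tau(z_i)\Big)\leq\exp\Big(C\int_\C(e^{\tau}-1)\Big).
\end{equation*}
\end{lem}
The second controls the field created by distant particles.
\begin{lem}[Far Field]\label{far field}
Let $o\in\C$ and $r\geq1$, and set
\begin{equation}\label{def h}
h(z):=\sum_{|z_i-o|>10r}\log\Big(1-\frac{z-o}{z_i-o}\Big)-\bar o\,(z-o),\qquad M:=\max_{|z-o|\leq2r}|h(z)|.
\end{equation}
There are $c,C>0$, independent of $o$ and $r$, such that $\E\big[\indic_{\#D(o,r)\geq1}\,e^{cM/r^2}\big]\leq C$.
\end{lem}
The third bounds the number of points from below.
\begin{lem}[Holes]\label{holes}
There is $R\geq1$, depending only on $m$, with the following property. If $y_1,\dots,y_n\in D(0,\sqrt N-1)$ have mutual distances at least $4R$, then
\begin{equation*}
\P\big(\text{at least $n/100$ of the discs $D(y_k,R)$ are empty}\big)\leq2e^{-n}.
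\end{equation*}
\end{lem}

\subsection{Fluctuations}
The following known result is used only in \S\ref{Section Topological}.
\begin{prop}[\cite{LS18,S23}]\label{CLT}
Assume (\ref{bulk}), let $\theta$ be a fixed smooth real function supported in $Q_0$, and let $f=\theta((\cdot-z_0)/L)$. Then for every real $\lambda$,
\begin{equation*}
\lim_{N\to\infty}\log\E\exp\big(\lambda\Fluct(f)\big)=\frac{\lambda^2}{8\pi m}\int|\nabla\theta|^2.
\end{equation*}
In particular, $\E\,\Fluct(f)^2\to\frac1{4\pi m}\int|\nabla\theta|^2$.
\end{prop}
Macroscopic and power scales are treated in \cite{LS18}, and all diverging scales in \cite{S23}. The latter centers at the thermal equilibrium measure. For a quadratic potential, the density of that measure differs from $1/\pi$ in the bulk by less than any power of $N$ \cite{AS22}, so the two centerings agree up to $o(1)$.

\section{Upper Bound on the Entropies}\label{Section Upper}
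Here we prove Theorem \ref{upper}. By monotonicity we may assume that $p:=2\alpha\leq1$. Constants in this section may depend on $p$.

\subsection{Splitting an Exponential Kernel}
The next lemma measures the cost of a bilinear coupling between the two sides. The point is that this cost is only logarithmic in the strength of the coupling.
\begin{lem}\label{splitting}
Let $K$ be a square integrable kernel of the form
\begin{equation*}
K(X,Y)=F(X,Y)\exp\Big(\sum_it_iu_i(X)v_i(Y)\Big),
\end{equation*}
where $|u_i|,|v_i|\leq1$, $\sum_i|t_i|^p<\infty$, and $F$ is a sum of $d$ products of a function of $X$ and a function of $Y$. Then
\begin{equation*}
\|K\|_p^p\leq d\,\exp\Big(C\sum_i\log(1+|t_i|^p)\Big)\|K\|_2^p.
\end{equation*}
\end{lem}
\begin{proof}
For each of the finitely many $i$ with $|t_i|>1$, cut the unit disc into at most $C|t_i|$ pieces of diameter at most $|t_i|^{-1/2}$. Specifying the pieces that contain $u_i(X)$ and $v_i(Y)$ partitions the domain into at most $\prod_{|t_i|>1}(C|t_i|)^2$ rectangles. On one such rectangle $R$, choose points $u_i^0,v_i^0$ in the specified pieces. Then $t_iu_iv_i$ differs from $t_i(u_i-u_i^0)(v_i-v_i^0)$ by a function of $X$ plus a function of $Y$, and therefore
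\begin{equation*}
K\indic_R=\tilde F\exp\Big(\sum_is_i\tilde u_i(X)\tilde v_i(Y)\Big),\qquad |s_i|=\min(1,|t_i|),\quad|\tilde u_i|,|\tilde v_i|\leq1,
\end{equation*}
where $\tilde F$ is again a sum of $d$ products. Since $|\tilde F|\leq e^{\sum|s_i|}|K|$, (\ref{Schatten}) gives $\|\tilde F\|_p^p\leq d\,e^{p\sum|s_i|}\|K\|_2^p$. Expanding the exponential and using (\ref{Schatten}) again,
\begin{equation*}
\|K\indic_R\|_p^p\leq\|\tilde F\|_p^p\prod_i\sum_{q\geq0}\Big(\frac{|s_i|^q}{q!}\Big)^p\leq d\,\exp\Big(C\sum_i|s_i|^p\Big)\|K\|_2^p.
\end{equation*}
It remains to sum over the rectangles.
\end{proof}

\subsection{Decomposition over Scales}
Write $P=\Per(\Omega)$ and $r=2^{J+1}$, and pick $o\in\Omega$, so that $\Omega\subset D(o,r)$. Note that $P\geq(1+J)^3$. We call a particle \textit{far} if its distance to $o$ exceeds $10r$. For a square $Q$, let $X_Q$ be the set of particles of $X$ in $Q$, and $Y_Q$ the set of particles of $Y$ in $Q$ that are not far.

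Two squares of $\mathcal D_j$ are \textit{neighbors} if their closures meet; in particular a square is its own neighbor. We consider ordered pairs $\pi=(Q,Q')$ of squares of the same grid $\mathcal D_j$ such that $Q$ meets $\Omega$ and $Q'$ meets $\Omega^c$, and write $j(\pi)=j$. Let $\mathcal N$ consist of the pairs of neighbors with $j=0$. Let $\mathcal M$ consist of the pairs with $0\leq j\leq J+4$ which are not neighbors, but whose parents are. Both squares of a pair in $\mathcal N\cup\mathcal M$ are within distance $C2^j$ of $\partial\Omega$, and $N_j\leq N_J$ for $j\geq J$. Hence
\begin{equation}\label{pair count}
\sum_{\pi\in\mathcal N\cup\mathcal M}(1+j(\pi))^3\lesssim P.
\end{equation}
If $x\in X$, and $y\in Y$ is not far, then $|x-y|\leq11r<2^{J+5}$, so $x$ and $y$ lie in neighboring squares of $\mathcal D_{J+5}$. Following these squares down the scales, we find exactly one $(Q,Q')\in\mathcal N\cup\mathcal M$ with $x\in X_Q$ and $y\in Y_{Q'}$.

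The block $X=\emptyset$ of $\Psi_\Omega$ has rank at most one and contributes at most $1$ to $\|\Psi_\Omega\|_p^p$. To any other configuration we attach the \textit{label} $\omega$ consisting of the cardinalities $|X_Q|$ and $|Y_{Q'}|$ for all pairs in $\mathcal N\cup\mathcal M$, together with $|X|$ and $\lceil M\rceil$. Here $M$ is defined by (\ref{def h}) and is a function of $Y$. Each label defines a rectangle $R_\omega$, and $\|\Psi_\Omega\indic_{R_\omega}\|_2^2=\P(\omega)$. Set
\begin{equation*}
n_\pi:=|X_Q|+|Y_{Q'}|,\qquad n_\infty:=|X|+\lceil M\rceil,\qquad \mathcal T(\omega):=\sum_{\pi\in\mathcal N\cup\mathcal M}4^{-j(\pi)}n_\pi+\log^3(2+n_\infty).
\end{equation*}

\begin{prop}\label{one label}
There is a constant $C_1$ such that for every label $\omega$,
\begin{equation*}
\|\Psi_\Omega\indic_{R_\omega}\|_p^p\leq e^{C_1(P+\mathcal T(\omega))}\,\P(\omega)^{\alpha}.
\end{equation*}
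\end{prop}
\begin{proof}
Up to a function of $X$ times a function of $Y$, the kernel is $\prod_{x\in X,\,y\in Y}(x-y)^m$. We group its factors as above.

\textit{Pairs in $\mathcal N$.} The product of $x-y$ over $X_Q\times Y_{Q'}$ is a homogeneous polynomial of degree $|X_Q|$ in the $|Y_{Q'}|+1$ coefficients of $\prod_{y\in Y_{Q'}}(z-y)$, and its own coefficients depend only on $X$. It is thus a sum of at most $\binom{n_\pi}{|X_Q|}\leq2^{n_\pi}$ products. The pairs in $\mathcal N$ together give a factor $F$ as in Lemma \ref{splitting}, with $\log d\leq m\sum_{\mathcal N}n_\pi$.

\textit{Pairs in $\mathcal M$.} Let $w,w'$ be the centers of $Q,Q'$, so that $|w-w'|\geq2^{j+1}$. Write $x=w+2^{j-1/2}\xi$ and $y=w'+2^{j-1/2}\eta$ with $|\xi|,|\eta|\leq1$. Then $x-y=(w-w')(1+\kappa(\xi-\eta))$ with $|\kappa|\leq2^{-3/2}$, and
\begin{equation*}
\log(1+\kappa(\xi-\eta))=\sum_{k,l\geq0}c_{kl}\,\xi^k\eta^l,\qquad|c_{kl}|\leq(2|\kappa|)^{k+l}\leq2^{-(k+l)/2}.
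\end{equation*}
The linear statistics $\sum_{X_Q}\xi^k$ and $\sum_{Y_{Q'}}\eta^l$ are bounded by $n_\pi$. On $R_\omega$, the factor belonging to $\pi$ is therefore a constant multiple of
\begin{equation}\label{multipole}
\exp\Big(\sum_{k,l\geq0}t_{kl}\,u_k(X)v_l(Y)\Big),\qquad|u_k|,|v_l|\leq1,\quad|t_{kl}|\leq m\,n_\pi^2\,2^{-(k+l)/2}.
\end{equation}
There are $O(\log^2(2+n_\pi))$ indices with $k+l\leq C\log(2+n_\pi)$, and the remaining coefficients decay geometrically. Thus
\begin{equation*}
\sum_{k,l}\log(1+|t_{kl}|^p)\lesssim\log^3(2+n_\pi)\lesssim(1+j)^3+4^{-j}n_\pi.
\end{equation*}

\textit{Far particles.} Since $|X|$ is fixed on $R_\omega$, their factor is $\exp(m\sum_{x\in X}h(x))$ times a function of $X$ and a function of $Y$. By Cauchy's estimates, $h(z)=\sum_{k\geq1}b_k((z-o)/r)^k$ with $|b_k|\leq2^{-k}M$. This factor is again of the form (\ref{multipole}), with $k=l$ and with $n_\infty$ in place of $n_\pi$.

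Lemma \ref{splitting} and (\ref{pair count}) now give the claim.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{upper}]
We first show that for every $\lambda>0$,
\begin{equation}\label{moment T}
\E\big[\indic_{X\neq\emptyset}\,e^{\lambda\mathcal T}\big]\leq e^{C_\lambda P}.
\end{equation}
The sum over $\pi$ in $\mathcal T$ is at most $\sum_i\tau(z_i)$, where $\tau=\sum_\pi4^{-j(\pi)}(\indic_Q+\indic_{Q'})$. A square belongs to a bounded number of pairs, so $\tau\lesssim1$, and $\int\tau\lesssim P$ by (\ref{pair count}). Lemma \ref{crowding} bounds every exponential moment of this part by $e^{C_\lambda P}$. Next, Lemmas \ref{crowding} and \ref{far field} give $\E[\indic_{X\neq\emptyset}e^{cn_\infty/r^2}]\leq C$ for some $c>0$, while
\begin{equation*}
2\lambda\log^3(2+n_\infty)\leq C_\lambda(1+J)^3+c\,n_\infty/r^2.
\end{equation*}
Cauchy--Schwarz yields (\ref{moment T}).

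In particular $\P(\omega)\leq e^{C_\lambda P-\lambda\mathcal T(\omega)}$. Take $\lambda=(C_1+1)/\alpha$. By (\ref{Schatten}) and Proposition \ref{one label},
\begin{equation*}
\Tr\varrho_\Omega^\alpha\leq1+e^{CP}\sum_\omega e^{-\mathcal T(\omega)}\leq1+Ce^{CP}\prod_{\pi\in\mathcal N\cup\mathcal M}\big(C4^{j(\pi)}\big)^2,
\end{equation*}
where each entry of $\omega$ was summed freely over the nonnegative integers. By (\ref{pair count}), the right side is at most $e^{C'P}$.
\end{proof}

\begin{coro}\label{consequences}
Let $\lambda_1\geq\lambda_2\geq\dots$ be the eigenvalues of $\varrho_\Omega$. For all $q>0$ and all integers $d\geq1$,
\begin{equation*}
\sum_{k>d}\lambda_k\leq e^{C_q\Per(\Omega)}d^{-q}.
\end{equation*}
Moreover, if $\Omega$ is a bounded open set whose boundary consists of finitely many disjoint Jordan curves, each of length at least $1$, then $S(\Omega)\leq C|\partial\Omega|$ with $C$ depending only on $m$.
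\end{coro}
\begin{proof}
For the first claim, take $\alpha=1/(1+q)$ and combine $\lambda_d^\alpha\leq d^{-1}\Tr\varrho_\Omega^\alpha$ with $\sum_{k>d}\lambda_k\leq\lambda_d^{1-\alpha}\Tr\varrho_\Omega^\alpha$. For the second, subadditivity and the identity $S(E)=S(E^c)$ bound $S(\Omega)$ by the sum of the entropies of the interiors of the curves. Theorem \ref{upper} applies to each of them.
\end{proof}

\section{Lower Bound on the Entropies}\label{Section Lower}
The upper bound of Theorem \ref{area} follows from Theorem \ref{upper}. Since $S_\alpha\geq S_\infty$, it remains to show that $\|\Psi_\Omega\|_\op\leq e^{-cL}$. Let $R$ be the constant of Lemma \ref{holes}.

\subsection{Estimate at a Single Site}
Let $U,V$ be discs of radius $R+1$ with disjoint closures, and let $U',V'$ be the concentric discs of radius $R$. Fix an integer $T\geq2$. For $n_1+n_2\leq T$ and a polynomial $F$, we view
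\begin{equation}\label{site function}
\psi=\prod_{i<j}(z_i-z_j)^m\prod_{i=1}^{n_1+n_2}F(z_i)e^{-m|z_i|^2/2}
\end{equation}
as a kernel on $U^{n_1}\times V^{n_2}$. Given $\theta>0$, let the weight $w$ equal $1$ if both $U'$ and $V'$ contain a particle, and $e^{-\theta}$ otherwise.

\begin{lem}\label{site}
There is $\theta\in(0,\frac12]$, depending only on $m$, $T$ and the pair $(U,V)$ up to translation, such that $\|\,w|\psi|\,\|_\op\leq e^{-\theta/3}\|\psi\|_2$ for every $\psi$ of the form (\ref{site function}).
\end{lem}
\begin{proof}
Normalize $\|\psi\|_2=1$ and regard $|\psi|^2$ as a probability density. If the event $\{w=1\}$ has probability less than $\frac12$, then $\|w\psi\|_2^2\leq\frac12(1+e^{-2\theta})\leq e^{-2\theta/3}$ for any $\theta\leq\frac12$, and we are done.

Otherwise, by symmetry, the first particle of each side lies in the corresponding inner disc with joint probability at least $2\delta$, where $\delta:=1/(4T^2)$. Freeze the other particles, and let $\phi(x,y)$ be the resulting normalized modulus. With probability at least $\delta$ over the frozen particles, $\int_{U'\times V'}\phi^2\geq\delta$. The sub-mean value inequality on unit discs gives $\phi\leq C$ on $U'\times V'$. Furthermore,
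\begin{align*}
1-\|\phi\|_\op^4\geq1-\|\phi\|_4^4&=\frac12\int\big(\phi(x,y)\phi(x',y')-\phi(x,y')\phi(x',y)\big)^2\\
&=\frac12\int\phi(x,y)^2\phi(x',y')^2\left(1-\left|\frac{(x-y')(x'-y)}{(x-y)(x'-y')}\right|^m\right)^2.
\end{align*}
The last parenthesis is invariant under translations and vanishes only on a null set. Because $\phi\leq C$, there is $\eta>0$ such that the part of $(U'\times V')^2$ where its absolute value is below $\eta$ has mass at most $\delta^2/2$ for $\phi^2\otimes\phi^2$. Hence $\|\phi\|_\op^2\leq1-c$ whenever $\int_{U'\times V'}\phi^2\geq\delta$. By (\ref{freezing}) we get $\|\,|\psi|\,\|_\op^2\leq1-c\delta$, and we choose $\theta$ small enough that $1-c\delta\leq e^{-2\theta/3}$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{area}]
In suitable coordinates, a portion of $\partial\Omega_0$ is a Lipschitz graph, with $\Omega_0$ below it. Let $\mathbf e$ be the vertical unit vector and $\ell$ a large constant, which is chosen last. On the corresponding portion of $\partial\Omega$ pick $n\geq cL/\ell$ points $p_k$ with $|p_k-p_l|\geq\ell|k-l|$. For a constant $\Lambda\geq4$ depending on $\Omega_0$, and for $L_0$ large, the discs
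\begin{equation*}
U_k:=D(p_k-\Lambda R\,\mathbf e,R+1),\qquad V_k:=D(p_k+\Lambda R\,\mathbf e,R+1)
\end{equation*}
lie in $\Omega$ and in $\Sigma\setminus\Omega$ respectively.

Call the site $k$ \textit{light} if $\#(U_k\cup V_k)\leq T$, and \textit{good} if in addition both $U_k'$ and $V_k'$ are occupied. By Lemma \ref{crowding}, we can choose $T$ depending only on $m$ and $R$ so that, with probability at least $1-e^{-n}$, fewer than $n/20$ sites fail to be light. Applying Lemma \ref{holes} to the $2n$ centers, we see that the event $\mathcal G$ that at least $9n/10$ sites are good satisfies $\P(\mathcal G^c)\leq3e^{-n}$. Therefore
\begin{equation}\label{good part}
\|\Psi_\Omega\|_\op\leq\|\,|\Psi_\Omega|\indic_{\mathcal G}\|_\op+\sqrt3\,e^{-n/2}.
\end{equation}

Partition the domain into rectangles by specifying $|X|$ and which particles lie in each of the $2n$ discs. This determines the light sites. Within a rectangle, freeze all particles except those at light sites, and call the resulting kernel $K_\omega$. If $x$ is at site $k$ and $y$ at site $l\neq k$, then
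\begin{equation*}
x-y=\frac{(x-p_l)(p_k-y)}{p_k-p_l}\left(1+O\Big(\frac{\Lambda^2R^2}{\ell^2|k-l|^2}\Big)\right).
\end{equation*}
The first factor on the right is a polynomial in $x$ times a polynomial in $y$. It follows that there are kernels $\psi_k$ of the form (\ref{site function}) and a constant $c_\omega$ with
\begin{equation*}
e^{-C_2n/\ell^2}\,c_\omega\prod_{k\text{ light}}|\psi_k|\leq|K_\omega|\leq e^{C_2n/\ell^2}\,c_\omega\prod_{k\text{ light}}|\psi_k|,
\end{equation*}
where $C_2$ does not depend on $\ell$. If the rectangle meets $\mathcal G$, it has at least $9n/10$ light sites, and $\indic_{\mathcal G}\leq e^{\theta n/10}\prod_{k\text{ light}}w_k$. Both $\|\cdot\|_\op$ and $\|\cdot\|_2$ are multiplicative under tensor products, so Lemma \ref{site} gives
\begin{equation*}
\|\,|K_\omega|\indic_{\mathcal G}\|_\op\leq\exp\Big(\frac{\theta n}{10}-\frac{3\theta n}{10}+\frac{2C_2n}{\ell^2}\Big)\|K_\omega\|_2\leq e^{-\theta n/10}\|K_\omega\|_2
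\end{equation*}
once $\ell$ is large. By (\ref{freezing}), the first term in (\ref{good part}) is at most $e^{-\theta n/10}$. Thus $\|\Psi_\Omega\|_\op\leq e^{-cL}$ for $L\geq L_0$.
\end{proof}

\section{Topological Entropy Estimate}\label{Section Topological}
We now prove Theorem \ref{topological}. We assume (\ref{bulk}) throughout, and all limits are as $N\to\infty$.

\subsection{Unitary Transport}
Write $z=x+iy$. For a real $f\in C_c^\infty(\C)$, define the divergence-free vector field $\mathsf X_f$ and the operator $K_f$ by
\begin{equation}
\mathsf X_f:=\frac1{2m}(f_x\partial_y-f_y\partial_x),\qquad K_f:=-i\mathsf X_f+f-\tfrac12(xf_x+yf_y).
\end{equation}
This is the Kostant--Souriau operator of geometric quantization. If $\Phi_f$ is the time-one flow of $\mathsf X_f$, then the unitary $T_f:=e^{iK_f}$ maps $\psi$ to $\psi\circ\Phi_f$ times a smooth phase. It is the identity on $L^2(E)$ if $f$ is locally constant on $E$ with values in $2\pi\mathbb Z$. A direct computation gives $[iK_f,K_g]=K_{\mathsf X_fg}$, and hence
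\begin{equation}\label{covariance}
T_f^{-k}K_gT_f^{k}=K_{g\circ\Phi_f^{-k}},\qquad k\in\mathbb Z.
\end{equation}
Let $K_f^{(i)}$ act on the $i$th particle, and define the seminorm
\begin{equation*}
\delta(f):=\Big\|\Big(\sum_{i=1}^NK_f^{(i)}-\mu(f)\Big)\Psi\Big\|.
\end{equation*}
By the spectral theorem,
\begin{equation}\label{almost eigen}
\big\|T_f^{\otimes N}\Psi-e^{i\mu(f)}\Psi\big\|\leq\delta(f).
\end{equation}

\begin{lem}\label{variance identity}
If $f$ is supported in $\Sigma$, then
\begin{equation*}
\delta(f)\leq\Big(\E\,\Fluct(f)^2-\frac1{4m}\E\sum_i|\nabla f(z_i)|^2+\frac1{m^2}\E\sum_i|\dbar^2f(z_i)|^2\Big)^{1/2}+\frac1{4m}\big(\E\,\Fluct(\Delta f)^2\big)^{1/2}.
\end{equation*}
In particular, $\delta(f)\to0$ for $f$ as in Proposition \ref{CLT}.
\end{lem}
\begin{proof}
Let $\fa=\dbar+mz/2$, so that $\fa^*=-\partial+m\bar z/2$, $[\fa,\fa^*]=m$ and $\fa_i\Psi=0$ for every $i$. One checks that
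\begin{equation}\label{ladder}
K_f=f-\frac1m\big((\dbar f)\,\fa^*+(\partial f)\,\fa\big),\qquad(\dbar f)\,\fa^*=\fa^*\circ\dbar f+\frac14\Delta f.
\end{equation}
Put $v_i=\dbar f(z_i)$. Since $\mu(\Delta f)=0$,
\begin{equation*}
\Big(\sum_iK_f^{(i)}-\mu(f)\Big)\Psi=\Big[\Fluct(f)\Psi-\frac1m\sum_i\fa_i^*(v_i\Psi)\Big]-\frac1{4m}\Fluct(\Delta f)\Psi.
\end{equation*}
We compute the squared norm of the bracket. From $\fa_i(\Fluct(f)\Psi)=v_i\Psi$ we get $\langle\Fluct(f)\Psi,\fa_i^*(v_i\Psi)\rangle=\E|v_i|^2$. The vectors $\fa_i^*(v_i\Psi)$ are pairwise orthogonal, because $\fa_j$ annihilates $\fa_i^*(v_i\Psi)$ for $j\neq i$. Finally, $\|\fa_i^*(v_i\Psi)\|^2=m\E|v_i|^2+\E|\dbar^2f(z_i)|^2$. As $|\dbar f|^2=\frac14|\nabla f|^2$, this proves the inequality.

Let $f=\theta((\cdot-z_0)/L)$. Proposition \ref{CLT}, applied to $\theta$ and to $|\nabla\theta|^2$, shows that $\E\,\Fluct(f)^2$ and $\frac1{4m}\E\sum_i|\nabla f(z_i)|^2$ both tend to $\frac1{4\pi m}\int|\nabla\theta|^2$. Applied to $|\dbar^2\theta|^2$ and $\Delta\theta$, it shows that the other two terms are $O(L^{-2})$.
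\end{proof}

\begin{remark}
The identity (\ref{anisotropy}) follows from (\ref{ladder}) and $\fa_i^*\Psi=m\big(\bar z_i-\sum_{j\neq i}(z_i-z_j)^{-1}\big)\Psi$. One symmetrizes the double sum, expands around $\mu$, and uses $\int\frac{\dbar f(w)}{z-w}\,d\mu(w)=f(z)$. Thus $\delta(f)$ is exactly the $L^2(\P)$ norm of the anisotropy term.
\end{remark}

\subsection{Construction of the Flux Sectors}
From now on we describe sets and functions in the coordinates $(s,t)$ given by $z=z_0+L\Theta(s,t)$. We fix two functions of $(s,t)$, both smooth, real and supported in $(-5,5)^2$.
\begin{itemize}
\item On a neighborhood of $[-4,4]^2$, the function $f$ depends only on $s$, equals $2\pi$ for $s\leq-\frac12$ and vanishes for $s\geq\frac12$.
\item The function $g$ equals $2\pi$ for $\|(s,t)\|\leq2$ and vanishes for $\|(s,t)\|\geq3$.
\end{itemize}
Let $\mathsf O:=\{\frac32<\|(s,t)\|<\frac72\}$ and $\sA':=\sA\cap\mathsf O$. Then $T_f$ is the identity on $L^2(\sB)$, and $T_g$ is the identity on $L^2(\mathsf O^c)$. Note that $\mathsf O\subset\sA'\sB\sC$.

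In these coordinates, $\Phi_f$ is the flow of a fixed smooth vector field for a time $L^{-2}$. The points of $\sA'$ that it moves satisfy $|s|\leq\frac12$ and $\frac32<t<\frac72$. For $0\leq k<m$ and large $N$, we therefore have
\begin{equation*}
T_f^{-k}L^2(\sA')=L^2(\Phi_f^k(\sA'))\subset L^2(\sA).
\end{equation*}
This subspace and $L^2(\sA')$ both have infinite codimension in $L^2(\sA)$. We can thus choose a unitary $U_k$ on $L^2(\C)$ with
\begin{equation}\label{def U}
U_k=\mathrm{Id}\quad\text{on }L^2(\sA^c),\qquad U_k^{-1}=T_f^{-k}\quad\text{on }L^2(\sA').
\end{equation}
Set $\Psi^k:=U_k^{\otimes N}\Psi$, and denote its reduced density matrices by $\varrho^k_E$.

\begin{prop}\label{sectors}
There is a primitive $m$th root of unity $\zeta$ such that for $0\leq k<m$,
\begin{enumerate}
\item $\varrho^k_{\sB\sC}=\varrho_{\sB\sC}$ and $\varrho^k_{\sB}=\varrho_{\sB}$;
\item $\|\varrho^k_{\sA'\sB}-\varrho_{\sA'\sB}\|_1\to0$, and $\varrho^k_{\sA'\sB}$ has finite entropy;
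\item $\|T_g^{\otimes N}\Psi^k-e^{i\mu(g)}\zeta^k\Psi^k\|\to0$.
\end{enumerate}
\end{prop}
\begin{proof}
The first item holds because $U_k$ acts only in $\sA$.

For the second, $U_kT_f^{-k}$ is the identity on $L^2(\sA'\sB)$. Hence $\Psi^k$ has the same reduced density matrix on $\sA'\sB$ as $T_{kf}^{\otimes N}\Psi$. By (\ref{almost eigen}) and Lemma \ref{variance identity}, the latter vector is within $o(1)$ of $e^{ik\mu(f)}\Psi$. Its entropy on $\sA'\sB$ is $S(\Phi_f^k(\sA'\sB))$, which is finite by Theorem \ref{upper}.

For the third, let $g_k$ equal $g\circ\Phi_f^{-k}$ on $\{t>0\}$ and $g$ on $\{t\leq0\}$. In the strip $\{|t|<1\}$, the function $g$ is constant near each point moved by $\Phi_f$. The two definitions agree there, so $g_k$ is smooth. We claim that
\begin{equation}\label{conjugation}
U_k^{-1}T_gU_k=T_{g_k}.
\end{equation}
By (\ref{def U}), $U_k^{-1}$ acts as $T_f^{-k}$ on $\mathsf O\cap\{t>1\}$ and as the identity on the rest of $\mathsf O$. These two actions coincide on $\mathsf O\cap\{|t|<\frac32\}$. Thus $U_k^{-1}$ maps $L^2(\mathsf O)$ onto $L^2(\mathsf O_k)$, for an open set $\mathsf O_k$, by a diffeomorphism and a smooth phase. Since (\ref{covariance}) is an identity between differential operators, this map carries $K_g$ on $\mathsf O$ to $K_{g_k}$ on $\mathsf O_k$. The fields $\mathsf X_g$ and $\mathsf X_{g_k}$ are compactly supported in $\mathsf O$ and $\mathsf O_k$, so it also carries $T_g$ to $T_{g_k}$. On the orthogonal complements both operators are the identity, and (\ref{conjugation}) follows.

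Expanding the flow, we find
\begin{equation*}
g_k-g=-k\,\indic_{t>0}\,\mathsf X_fg+O(L^{-4}),\qquad|\nabla^2(g_k-g)|\lesssim L^{-4}.
\end{equation*}
All of these functions are supported in $z_0+LQ_0$, and $\indic_{t>0}\mathsf X_fg$ is $L^{-2}$ times a fixed smooth function of $(s,t)$. Proposition \ref{CLT} and Lemma \ref{crowding} show that $\Fluct(g_k-g)$ and $\Fluct(\Delta(g_k-g))$ are $O(L^{-2})$ in $L^2(\P)$. Lemma \ref{variance identity} then gives $\delta(g_k)\leq\delta(g)+\delta(g_k-g)\to0$. The integral of $df\wedge dg$ is invariant under diffeomorphisms up to sign, so
\begin{equation*}
\mu(g_k)-\mu(g)=-\frac{k}{2\pi m}\int_{t>0}df\wedge dg+o(1)=\mp\frac{k}{2\pi m}\int_{t>0}f'(s)\,\partial_tg\,ds\,dt+o(1)=\mp\frac{2\pi k}m+o(1),
\end{equation*}
with the sign determined by the orientation of $\Theta$. The third item follows from (\ref{conjugation}) and from (\ref{almost eigen}) applied to $g_k$.
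\end{proof}

\subsection{Conclusion}\label{SSA section}
\begin{proof}[Proof of Theorem \ref{topological}]
We follow \cite{Le24}. Order the regions as $\sA\setminus\sA'$, $\sA'$, $\sB$, $\sC$ and the rest of the plane, so that every union below is consecutive. All entropies that appear are finite, by Theorem \ref{upper}, Proposition \ref{sectors} and subadditivity. Let $I_k$ denote (\ref{CMI}) computed in the state $\Psi^k$. Strong subadditivity \cite{LR73} and the fact that $U_k$ acts only in $\sA$ give
\begin{equation}\label{processing}
I_k(\sA':\sC\,|\,\sB)\leq I_k(\sA:\sC\,|\,\sB)=I(\sA:\sC\,|\,\sB).
\end{equation}
Writing $S$ also for the entropy of a density matrix, introduce the Holevo quantity
\begin{equation*}
\chi(E):=S\Big(\frac1m\sum_{k=0}^{m-1}\varrho_E^k\Big)-\frac1m\sum_{k=0}^{m-1}S(\varrho^k_E).
\end{equation*}
Strong subadditivity for the uniform mixture of the $\Psi^k$ reads
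\begin{equation}\label{mixture}
\frac1m\sum_{k=0}^{m-1}I_k(\sA':\sC\,|\,\sB)\geq\chi(\sA'\sB\sC)+\chi(\sB)-\chi(\sA'\sB)-\chi(\sB\sC).
\end{equation}
We evaluate the right side with Proposition \ref{sectors}. By the first item, $\chi(\sB)=\chi(\sB\sC)=0$. Next, $\log m-\chi(E)$ is the conditional entropy of the index $k$ given $E$. By the Alicki--Fannes inequality \cite{AF04}, its modulus of continuity in trace norm depends only on $m$, so the second item gives $\chi(\sA'\sB)\to0$. Finally, $T_g^{\otimes N}$ acts only in $\sA'\sB\sC$, and by the third item a measurement of this unitary identifies $k$ with probability tending to one. The inequalities of Holevo and Fano give $\chi(\sA'\sB\sC)\geq\log m-o(1)$. Combining (\ref{processing}) and (\ref{mixture}) completes the proof.
\end{proof}

\appendix
\section{Proofs of the Local Laws}\label{Appendix}
We write $\Psi^{i\to z}$ for the value of $\Psi$ when $z_i$ is replaced by $z$.

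\begin{proof}[Proof of Lemma \ref{crowding}]
This is the isotropic averaging argument of \cite{T24}, which we include for completeness. Consider any number $n$ of particles with density proportional to $e^{-2mH}$, where
\begin{equation*}
H=-\sum_{i<j}\log|z_i-z_j|+\sum_i\Big(\frac{|z_i|^2}2-\log|F(z_i)|\Big)
\end{equation*}
and $F$ is any nonzero polynomial. We claim that the one-point function is bounded by a constant depending only on $m$.

Displace $j$ of the particles by independent vectors, uniform in $D(0,t)$. On average the quadratic part of $H$ increases by $jt^2/4$, and by superharmonicity none of the logarithmic terms increases. If these particles lie in $D(x,r)$ and $t=9r$, the mean energy of each pair among them decreases by at least $\log\frac92-\frac12>1$. Let $G(j,r):=\E\binom{\#D(x,r)}j$. Jensen's inequality and integration over $D(x,r)^j$ give
\begin{equation*}
G(j,r)\leq e^{42mjr^2-mj(j-1)}G(j,10r)\leq e^{42mjr^2-mj(j-1)}\big(2^{200j}+G(100j,10r)\big).
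\end{equation*}
The second step uses $\binom qj\leq\binom q{100j}$ for $q>200j$. Take $j=j_0r^2$ with $r\in\{1,10,100,\dots\}$, and $j_0$ so large that the exponential factor is at most $2^{-200j-1}$. Since $G(j,r)=0$ for $j>n$, downward induction gives $G(j_0,1)\leq1$, whence $\E\,\#D(x,1)\leq j_0+1$. The same averaging with $j=t=1$ bounds the one-point function at $x$ by $C\,\E\,\#D(x,1)$. This proves the claim.

Let $\rho_k$ be the correlation functions of $\P$. The ratio $\rho_k(x_1,\dots,x_k)/\rho_{k-1}(x_1,\dots,x_{k-1})$ is the one-point function at $x_k$ of such a system, with $F(z)=\prod_{i<k}(z-x_i)$. Hence $\rho_k\leq C^k$, and the lemma follows by expanding $\prod_i(1+(e^{\tau(z_i)}-1))$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{far field}]
Define
\begin{equation*}
W:=\sum_{z_i\in D(o,r)}\int_{D(o,6r)}\frac{|\Psi^{i\to z}|^2}{|\Psi|^2}\,dz,\qquad\text{so that}\qquad\E W=\pi r^2\,\E\,\#D(o,6r)\lesssim r^4.
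\end{equation*}
Suppose that $z_i\in D(o,r)$. Let $q$ be the monic polynomial whose roots are the other particles within distance $10r$ of $o$, let $n$ be its degree, and put $G(z):=q(z)e^{h(z)-h(z_i)}/q(z_i)$. On $D(o,6r)$ we have
\begin{equation*}
|\Psi^{i\to z}/\Psi|^{1/m}=|G(z)|\,e^{-|z-o|^2/2+|z_i-o|^2/2}\geq e^{-18r^2}|G(z)|.
\end{equation*}
The sub-mean value inequality gives $\log|G|\leq18r^2+\log_+W$ on the circle $|z-o|=5r$. For any $y\in\C$, the Poisson integral of $\log|\cdot-y|$ over this circle is at least $\log r$ on $D(o,4r)$. Since $|q(z_i)|\leq(11r)^n$, we obtain
\begin{equation*}
\mathrm{Re}\,(h(z)-h(z_i))\leq18r^2+\log_+W+n\log11\qquad\text{on }D(o,4r).
\end{equation*}
The Borel--Carath\'eodory inequality and $h(o)=0$ now give $M\lesssim r^2+\log_+W+\#D(o,10r)$. We conclude by Cauchy--Schwarz, using Lemma \ref{crowding} and $\E\,e^{\log_+W/r^2}\leq(1+\E W)^{1/r^2}\leq C$.
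\end{proof}

\begin{proof}[Proof of Lemma \ref{holes}]
\textit{Step 1: peak polynomials.} For every $y\in\Sigma$ there is a polynomial $q$ of degree less than $N$, with $q(y)\neq0$, such that
\begin{equation}\label{peak}
|q(z)|e^{-|z|^2/2}\leq C(1+|z-y|)^{-3}\,|q(y)|e^{-|y|^2/2},\qquad z\in\C.
\end{equation}
Let $t=|y|$. If $t<4$, take $q=1$. Otherwise set $d=\lfloor t^2-2t\rfloor$, $b=\lfloor t/2\rfloor$, $u=z/y$ and $q(z)=u^d(1+u+\dots+u^{b-1})^3$. Then
\begin{equation*}
\frac{|q(z)|}{|q(y)|}\leq\max\big(|u|^d,|u|^{d+3b}\big)\min\Big(1,\frac8{|z-y|}\Big)^3.
\end{equation*}
For $\nu\in\{d,d+3b\}$, the function $x\mapsto\nu\log x-x^2/2$ has second derivative at most $-1$, and its derivative at $t$ lies in $[-3,3]$. So $|u|^\nu e^{-(|z|^2-t^2)/2}\leq e^{9/2}$, which proves (\ref{peak}).

Lagrange interpolation of $q$ at the particles, together with (\ref{peak}), gives
\begin{equation}\label{Lagrange}
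1\leq\sum_i\varphi_k(z_i)\,|\Psi^{i\to y}/\Psi|^{1/m}\quad\text{for }y\in D(y_k,1),\qquad\varphi_k(z):=C(1+|z-y_k|)^{-3}.
\end{equation}

\textit{Step 2: the surroundings of the discs.} Let $D_k=D(y_k,R)$ and $s_k=\sum_{z_i\notin D_k}\varphi_k(z_i)$. The function $\tau=R\sum_k\varphi_k\indic_{D_k^c}$ satisfies $\tau\leq C$ and $\int\tau\leq Cn$, with $C$ independent of $R$. By Lemma \ref{crowding}, the probability that $s_k>1$ for at least $n/200$ indices is at most $e^{Cn-Rn/200}$. This is less than $e^{-n}$ for large $R$.

\textit{Step 3: filling the holes one at a time.} Fix $I\subset\{1,\dots,n\}$. For $I'\subset I$, let $\mathcal E(I')$ be the event that
\begin{itemize}
\item $D_k$ is empty for $k\in I'$, and contains at most one particle for $k\in I\setminus I'$;
\item for each $k\in I$, the sum of $\varphi_k$ over the particles outside $\bigcup_{l\in I}D_l$ is at most $1$.
\end{itemize}
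Let $k\in I'$. On $\mathcal E(I')$ we have $\sum_i\varphi_k(z_i)\leq1+CR^{-3}\leq2$. By (\ref{Lagrange}) and H\"older's inequality,
\begin{equation*}
|\Psi|^2\leq4^m\sum_i\varphi_k(z_i)|\Psi^{i\to y}|^2\qquad\text{for }y\in D(y_k,1).
\end{equation*}
Here $z_i\notin D_k$. Replacing $z_i$ by $y$ produces a configuration in $\mathcal E(I'\setminus\{k\})$ whose only particle in $D_k$ is the $i$th. Integrating over $\mathcal E(I')$ and over $y$, and exchanging the names of $z_i$ and $y$, we get
\begin{equation*}
\pi\,\P(\mathcal E(I'))\leq4^m\Big(\int_{D_k^c}\varphi_k\Big)\P(\mathcal E(I'\setminus\{k\}))\leq\frac CR\,\P(\mathcal E(I'\setminus\{k\})).
\end{equation*}
By induction, $\P(\mathcal E(I))\leq(C/R)^{|I|}$.

If at least $n/100$ discs are empty and the event of Step 2 does not occur, then $\mathcal E(I)$ holds for some $I$ with $|I|\geq n/200$. This has probability at most $2^n(C/R)^{n/200}$, which is less than $e^{-n}$ for large $R$.
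\end{proof}

\end{document}
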